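\documentclass[12pt,leqno,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{definition}[para]{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\numberwithin{equation}{para}

\newcommand\Hg{\operatorname{Hg}}
\newcommand\vol{\operatorname{vol}}
\newcommand\inter{\operatorname{int}}
\newcommand\chibar{\bar\chi}
\newcommand\HH{\mathbb H}
\newcommand\ZZ{\mathbb Z}
\newcommand\EE{\mathbb E}
\newcommand\nb{\mathcal N}
\newcommand\calf{\mathcal F}

\begin{document}

\title{Volume, Heegaard genus and incompressible surfaces in hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed, orientable hyperbolic $3$-manifold. We show that the Heegaard genus of $M$ is at most $(4/\pi e^2+\epsilon)\vol(M)+C_\epsilon(1+|\chi(\calf)|)$, where $\calf$ is any maximal system of disjoint, non-parallel incompressible surfaces in $M$. In particular, if $M$ is non-Haken and has large Heegaard genus $g$, then its volume is greater than $5.8g$. The proof sweeps out $M$ by random unions of large balls. As an application, we show that for large $g$ the manifolds of least volume with Heegaard genus, rank, or mod $2$ homology rank at least $g$ are Haken, and contain disjoint incompressible surfaces whose total genus is at least a fixed multiple of the volume.
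\end{abstract}

\maketitle

\section{Introduction}

The volume of a closed hyperbolic $3$-manifold $M$ gives a linear upper bound for its Heegaard genus $\Hg(M)$, and hence for the ranks of its fundamental group and its homology. This follows from the thick-thin decomposition (see \cite[Theorem 11]{Hu}), but with an enormous coefficient. Shalen \cite{Sh} raised the problem of finding bounds of the size suggested by examples. Our first main result gives a bound whose coefficient is
$$c_0=\frac{4}{\pi e^2}=0.1723\ldots,$$
at the cost of a term which measures the incompressible surfaces in $M$.

We write $\chibar=-\chi$. Incompressible surfaces are closed, orientable and embedded, and have no sphere components. A \emph{full system} in $M$ is a maximal collection of disjoint, pairwise non-parallel, connected incompressible surfaces. Full systems exist by Haken finiteness, and the empty collection is one exactly when $M$ is non-Haken.

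\begin{theorem}\label{main}
For every $\epsilon>0$ there is a constant $C$ with the following property. If $M$ is a closed, orientable hyperbolic $3$-manifold and $\calf$ is a full system in $M$, then
$$\Hg(M)\le(c_0+\epsilon)\vol(M)+C(1+\chibar(\calf)).$$
In particular, if $M$ is non-Haken and $\Hg(M)$ is sufficiently large, then $\vol(M)>5.8\,\Hg(M)$.
\end{theorem}

The term $\chibar(\calf)$ cannot be omitted. Indeed, $c_0$ is smaller than the ratio of homology rank to volume in a classical family of examples, the L\"obell manifolds. Because of this the theorem has a qualitative consequence, which is our second main result.

\begin{theorem}\label{extremal}
Let $\tau(M)$ denote any one of $\Hg(M)$, $\operatorname{rank}\pi_1(M)$ and $\dim H_1(M;\ZZ_2)$. There are constants $g_0$ and $\eta>0$ such that if $g\ge g_0$, and $M$ has least volume among closed, orientable hyperbolic $3$-manifolds with $\tau(M)\ge g$, then $M$ is Haken, and every full system $\calf$ in $M$ satisfies $\chibar(\calf)\ge\eta\vol(M)$.
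\end{theorem}

Earlier explicit results are of two kinds. Those of the first kind concern small volumes. For example, DeBlois and Shalen \cite{DS1} showed that a compact hyperbolic $3$-manifold with connected geodesic boundary of genus $2$ and Heegaard genus at least $5$ has volume greater than $6.89$, and they raised this to $7.32$ in \cite{DS2}. Those of the second kind hold for all volumes. Guzman and Shalen proved that $\dim H_1(M;\ZZ_p)<168.602\vol(M)$ for every prime $p$ \cite{GS1}, and that $\operatorname{rank}\pi_1(M)<1+157.497\vol(M)$ when $\pi_1(M)$ is $5$-free \cite{GS2}. (A group is \emph{$k$-free} if its subgroups of rank at most $k$ are free.) For non-Haken manifolds of large volume, Theorem \ref{main} divides these coefficients by more than $900$, and it bounds the larger invariant $\Hg(M)$.

The applications to closed manifolds in \cite{DS1} and \cite{DS2} rest on an alternative: either the fundamental group is $k$-free, or one finds an incompressible surface of small genus in $M$ or in a cover. The next theorem supplies a surface of controlled genus with no topological hypothesis, and also treats the $k$-free case.

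\begin{theorem}\label{dichotomy}
For every $\epsilon>0$ there is a constant $C$ with the following property. Let $N$ be a compact, orientable hyperbolic $3$-manifold whose boundary is empty or totally geodesic, and set
$$G=(c_0+\epsilon)\vol(N)+C(1+\chibar(\partial N)).$$
Then either $\Hg(N)\le G$, or $N$ contains a connected incompressible surface of genus at most $G$ which is not boundary-parallel. Furthermore, if $N$ is closed and $\pi_1(N)$ is $k$-free, then $k<G$.
\end{theorem}

These results do not determine the optimal ratio of Heegaard genus to volume among all hyperbolic $3$-manifolds, and we have no reason to think that $c_0$ is sharp for non-Haken ones. We have not computed $C$, so the theorems do not improve the known bounds for small volumes.

The proofs are assembled in Section \ref{sec:proofs}. The idea is to cover the manifold gradually by balls of a fixed large radius, with random centers, and to keep track of the genus of the boundary of their union. Random points of low intensity were used by Budzinski, Curien and Petri \cite{BCP} to bound Cheeger constants of hyperbolic surfaces, and by Fr\c{a}czyk, Mellick and Wilkens \cite{FMW} to bound ranks of lattices in higher rank. Random unions of balls in hyperbolic space itself are studied in \cite{HLS}. In our setting the balls may be far from embedded, and their self-intersections contribute to the genus. Section \ref{sec:prelim} shows that for a well-chosen radius the total is asymptotically no greater than the corresponding bound for embedded balls. This is why the Margulis constant affects $C$ but not $c_0$.

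The random construction is carried out in Section \ref{sec:random}, whose main result is Proposition \ref{sweep}. Section \ref{sec:chains} is topological. It adapts the thin position argument of Scharlemann and Thompson \cite{ST} to a sweepout which stops short of the Margulis tubes. A different relation between sweepouts and thin position, in terms of area, was found by Hoffoss and Maher \cite{HM}.

\section{Geometric preliminaries}\label{sec:prelim}

In this section and the next, $X$ is a complete, orientable hyperbolic $3$-manifold without cusps. The closed $r$-neighborhood of a set $Y\subset X$ is denoted $\nb_r(Y)$.

\begin{para}\label{notation}
Let $P\subset X$ be a finite set, with preimage $\widetilde P\subset\HH^3$. We call $r>0$ \emph{regular} for $P$ if it is not the radius of the smallest sphere through some two, three or four points of $\widetilde P$. A bounded interval contains only finitely many values which are not regular.

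Let $\tilde p$ be a lift of a point $p\in P$. We denote by $\Theta(p,P,r)$ the set of unit vectors $\xi$ at $\tilde p$ such that no point of $\widetilde P$ is at distance less than $r$ from $\exp(r\xi)$, and by $\theta(p,P,r)$ its area in the unit sphere. Equivalently, $\xi\in\Theta(p,P,r)$ if $\exp(r\xi)$ lies in the Voronoi cell of $\tilde p$. We let $n(p,P,r)$ be the number of points of $\widetilde P-\{\tilde p\}$ at distance less than $2r$ from $\tilde p$, and $n^*(p,P,r)$ the number of these which are not lifts of $p$. Finally we set
$$k(p,P,r)=-\sinh r\cosh r\,\frac{\partial}{\partial r}\theta(p,P,r),\qquad \kappa(P,r)=\sum_{p\in P}k(p,P,r).$$
The quantities attached to $p$ depend only on $P\cap\nb_{2r}(p)$, so they are also defined when $P$ is only locally finite.
\end{para}

For a compact $3$-manifold $W$, let $\sigma(W)$ be the sum of $\operatorname{genus}(F)-1$ over the components $F$ of $\partial W$ which are not spheres.

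\begin{lemma}\label{GB}
The function $\theta(p,P,r)$ is non-increasing and locally Lipschitz in $r$. If $r$ is regular for $P$, then
\begin{equation}\label{kbounds}
0\le k(p,P,r)\le2\pi n(p,P,r),\qquad k(p,P,r)\le k(p,\{p\},r)+2\pi n^*(p,P,r).
\end{equation}
Moreover $\nb_r(P)$ is then a $3$-manifold, and $\sigma(\nb_r(P))\le\kappa(P,r)/4\pi$.
\end{lemma}

\begin{proof}
The set $\Theta=\Theta(p,P,r)$ is the complement of $n(p,P,r)$ round disks. A point at distance $d<2r$ from $\tilde p$ contributes a disk whose angular radius $\rho$ satisfies $\cos\rho=\tanh(d/2)/\tanh r$. The disk grows with $r$, and its area $2\pi(1-\cos\rho)$ is locally Lipschitz. This gives the first assertion. Differentiating, we also find that
$$\frac{d\rho}{dr}=\frac{\cot\rho}{\sinh r\cosh r}.$$

If $r$ is regular, the sphere of radius $r$ about $\tilde p$ is transverse to the faces and edges of the Voronoi cell and misses its vertices. So $\partial\Theta$ consists of finitely many circles and circular arcs, and
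$$k(p,P,r)=\int_{\partial\Theta}\cot\rho\,ds.$$
The part of $\partial\Theta$ lying on any one circle contributes at most $2\pi\cos\rho$. The part which comes from other lifts of $p$ is contained in $\partial\Theta(p,\{p\},r)$. This proves (\ref{kbounds}).

By the same transversality, the frontier of $\nb_r(P)$ is a closed surface, obtained by gluing the sets $\Theta(p,P,r)$, $p\in P$, in pairs along their boundary arcs and circles. Let $F$ be a component of this surface, and let $\kappa_F\ge0$ be the contribution of its pieces to $\kappa(P,r)$. The geodesic curvature of $\partial\Theta$ is $-\cot\rho$. Summing the Gauss--Bonnet formula over the pieces of $F$ gives
$$2\pi\chi(F)=\theta_F-\kappa_F+\sum_w(2\pi-\alpha_w),$$
where $\theta_F\ge0$ is the total spherical area of the pieces, $w$ ranges over the vertices of $F$, and $\alpha_w$ is the angle sum at $w$. The tangent cone at $w$ to the complement of $\nb_r(P)$ is an intersection of half-spaces, and $\alpha_w$ is the sum of its face angles. Since the cone is convex, $\alpha_w\le2\pi$. Hence $4\pi(\operatorname{genus}(F)-1)\le\kappa_F$, and the last assertion follows.
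\end{proof}

\begin{lemma}\label{handles}
Let $P\subset P'$ be finite subsets of $X$, and let $r$ be regular for $P'$. Then, up to isotopy, $\nb_r(P')$ is obtained from $\nb_r(P)$ by attaching handles, of which at most $\sum_{p\in P'-P}n(p,P',r)$ have index $1$.
\end{lemma}

\begin{proof}
We use Morse theory for functions of min-type \cite{GR}. Suppose that near $x$ a function $f$ is the minimum of smooth functions $f_0,\ldots,f_i$ which agree at $x$. Then $x$ is \emph{critical} if $0$ lies in the convex hull of their gradients. It is \emph{non-degenerate} if the gradients are affinely independent, $0$ is interior to the simplex they span, and the restriction of $f$ to $\{f_0=\cdots=f_i\}$ has a non-degenerate critical point at $x$. Sublevel sets change by isotopy away from critical values. At a non-degenerate critical point a handle is attached, whose index is $i$ plus the index of the restriction. The Hessian of the restriction is the restriction of a convex combination of the Hessians of $f_0,\ldots,f_i$. So if these are positive definite, the index of the handle is $i$.

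For $q\in\widetilde P'$ define $f_q=L_q(\cosh d(\cdot,q)-\cosh r)$ on $\HH^3$, where $L_q$ is a large constant $L$ if $q\in\widetilde P$, and $L_q=1$ otherwise. Each $f_q$ has positive definite Hessian. The function $f=\min_qf_q$ descends to a proper function on $X$, and
$$\{f\le0\}=\nb_r(P'),\qquad\{f\le-\cosh r\}=\nb_{r_1}(P),$$
where $\cosh r_1=(1-1/L)\cosh r$. Take $L$ so large that every number in $[r_1,r]$ is regular for $P$. Then $\nb_{r_1}(P)$ is isotopic to $\nb_r(P)$, and the endpoints of $I=[-\cosh r,0]$ are not critical values.

We now make the critical points in $f^{-1}(I)$ non-degenerate. Cover $f^{-1}(I)$ by finitely many small open balls, each carrying a bump function which equals $1$ on it and is supported in a slightly larger embedded ball. For each lift of a bump function and each nearby $q$, add a small multiple of the lift to $f_q$, doing so equivariantly. The covering group acts freely on the lifted balls. Hence on any one of them the functions $f_q$ are changed by independent constants. The Hessians remain positive definite.

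By Sard's theorem, for generic constants the gradients of any functions $f_q$ which realize the minimum at a point are affinely independent. For a given finite set of indices $q$ there is at most one point where the $f_q$ agree and $0$ is in the convex hull of their gradients, since such a point minimizes the strictly convex function $\max_qf_q$. For generic constants no further $f_{q'}$ takes the same value there. Thus all critical points become non-degenerate.

It also follows that each pair $\{q,q'\}$ gives at most one critical point of index $1$. If its value lies in $I$ and the perturbation is small, then $d(q,q')<2r$. Furthermore $q$ and $q'$ do not both lie in $\widetilde P$, because no distance between points of $\widetilde P$ lies in $[2r_1,2r]$. Counting orbits of such pairs gives the lemma.
\end{proof}

For $x\in X$ we set
$$a(x,r)=\sinh^2r\;\theta(x,\{x\},r),\qquad v(x,r)=\int_0^ra(x,t)\,dt.$$
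Thus $v(x,r)$ is the volume of $\nb_r(x)$. Primes will denote derivatives with respect to $r$. The lemma below is the source of the constant $c_0$.

\begin{lemma}\label{average}
There is a function $h(x,r)\ge0$ such that, wherever $a'$ exists, we have for all $\lambda\ge0$
\begin{equation}\label{hbound}
-\sinh r\cosh r\left(\frac{\lambda a\,e^{-\lambda v}}{\sinh^2r}\right)'\le h(x,r),
\end{equation}
and such that
$$\frac1R\int_R^{2R}h(x,r)\,dr\le\frac{16}{e^2}+o(1)\quad\text{as }R\to\infty,$$
uniformly in $X$ and $x$.
\end{lemma}

\begin{proof}
Set $\gamma=a/v$ and $b=2a\coth r-a'$. Since $a/\sinh^2r$ is non-increasing, we have $b\ge0$ and
$$0\le\gamma\le\sinh^2r\Big/\int_0^r\sinh^2t\,dt=2+o(1)\quad\text{as }r\to\infty.$$
With $u=\lambda v$, the left side of (\ref{hbound}) equals
$$\coth r\left(\gamma^2u^2+\frac bv\,u\right)e^{-u}.$$
We have $u^2e^{-u}\le4/e^2$, $ue^{-u}\le1/e$, and $b/v=2\gamma\coth r-\gamma^2-\gamma'$. So (\ref{hbound}) holds with
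$$h=\coth r\left(\frac{4\gamma^2}{e^2}+\frac{b}{ev}\right)=\coth r\left[\left(\frac4{e^2}-\frac1e\right)\gamma^2+\frac{2\gamma\coth r}{e}-\frac{\gamma'}e\right].$$
The bracket is non-negative, and $\coth r\le\coth R$ on $[R,2R]$. Since $4/e^2>1/e$, the sum of its first two terms increases with $\gamma$, and so is at most $16/e^2+o(1)$. Since $\gamma$ is bounded and locally Lipschitz, the mean of $\gamma'$ over $[R,2R]$ is $O(1/R)$.
\end{proof}

\section{Sweeping out by random balls}\label{sec:random}

\begin{definition}
A compact, orientable $3$-manifold has \emph{width at most $G$} if it can be built from the empty set by attaching handles one at a time, so that at every stage every boundary component has genus at most $G$.
\end{definition}

Attaching a $1$-handle increases $\sigma$ by at most $1$, and attaching a handle of any other index does not increase it. Every boundary component has genus at most $\sigma+1$.

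\begin{proposition}\label{sweep}
For every $\epsilon>0$ there is a constant $C$ with the following property. Let $Q\subset X$ be a compact, connected $3$-dimensional submanifold whose fundamental group has non-cyclic image in $\pi_1(X)$. Let $A\ge0$ be a number such that
\begin{equation}\label{collar}
\vol\nb_t(\partial Q)\le Ae^{2t}\quad\text{for all }t\ge1.
\end{equation}
Then there are finitely many disjoint tubes $T_i$ about closed geodesics, and a compact $3$-dimensional submanifold $W\subset X$ containing $Q-\bigcup T_i$ and every $\partial T_i$, such that $W$ has width at most
$$(c_0+\epsilon)\vol(Q)+C(1+A).$$
\end{proposition}

We will use two facts about a Poisson process $P$ with intensity measure $\nu$ \cite[Theorems 4.1 and 18.7]{LP}. The first is Mecke's formula, $\EE\sum_{p\in P}f(p,P)=\int\EE f(p,P\cup\{p\})\,d\nu(p)$ for $f\ge0$. The second is the Poincar\'e inequality, $\operatorname{Var}f(P)\le\int\EE(f(P\cup\{x\})-f(P))^2\,d\nu(x)$ for square-integrable $f$.

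\begin{proof}
Set $V=\vol(Q)$. It suffices to prove the assertion with $\epsilon$ replaced by a universal multiple of $\epsilon$. The letter $C$ will denote constants which depend only on $\epsilon$.

\smallskip\noindent\textbf{Step 1: The choice of constants.}
Let $\ell(x)$ be the length of the shortest geodesic loop at $x$. Fix $\mu<1$ such that $2\mu$ is less than the Margulis constant. The components of $\{\ell<\mu\}$ are tubes about closed geodesics. Since $\ell$ is $2$-Lipschitz, their lifts to $\HH^3$ have pairwise disjoint open $(\mu/2)$-neighborhoods. Let $v_0$ be the volume of a ball of radius $\mu/4$ in $\HH^3$.

First choose $R\ge3$ so that the mean in Lemma \ref{average} is at most $16/e^2+\epsilon$. Let $\beta$ be the volume of a ball of radius $4R$ in $\HH^3$, and let $n_t$ be the largest cardinality of a $t$-separated subset of such a ball. Next choose $\Lambda$ so that
\begin{equation}\label{Lambda}
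(n_\mu+\Lambda\beta)e^{-\Lambda v_0}\le\epsilon v_0.
\end{equation}

For $0<\delta<\mu/2$ set
$$U=\{x\in Q:\ell(x)\ge\delta\},\qquad U^*=\{x\in U:\nb_{4R}(x)\not\subset U\}.$$
A point of $U^*$ lies in $\nb_{4R}(\partial Q)$, or else in the set $E$ of points of $Q$ within $4R$ of $\{\ell<\delta\}$. We have $\sinh(\ell(y)/2)\le e^{d(x,y)}\sinh(\ell(x)/2)$ for all $x$ and $y$. So given $t\ge1$, we have $\nb_t(E)\subset\{\ell<\mu\}$ once $\delta$ is small in terms of $t$ and $R$. Moving each point of $E$ a distance $t$ away from the core of its tube is then injective off the cores, and multiplies volume by at least $e^{2t}$. Hence $\vol(E)\le e^{-2t}\vol\nb_t(Q)\le e^{-2t}V+A$. We may therefore choose $\delta$, depending only on $\epsilon$, so that
\begin{equation}\label{delta}
\Lambda(4\pi\sinh2R\cosh2R+2\pi\Lambda\beta)\vol(U^*)\le\epsilon V+CA.
\end{equation}
Finally, choose an integer $J$ with $\Lambda(n_\delta+\Lambda\beta)\le\epsilon J$.

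Take a Poisson process of unit intensity on $X\times[0,\Lambda]$. For $0\le j\le J$ set $\lambda_j=j\Lambda/J$, and let $P_j\subset X$ be the projection of the points in $X\times[0,\lambda_j]$. Thus $P_j$ is a Poisson process of intensity $\lambda_j$. Set $S_j=P_j\cap U$, so that $\emptyset=S_0\subset S_1\subset\cdots\subset S_J$.

Let $Z$ be a maximal $1$-separated subset of $Q_\mu=\{x\in Q:\ell(x)\ge\mu\}$. Let $Z'$ be the set of those $z\in Z$ which have no point of $S_J$ within distance $\mu/4$, and set $S_{J+1}=S_J\cup Z'$. For $r\ge R$, the interior of $\nb_r(S_{J+1})$ contains $Q_\mu$. By Fubini's theorem, almost every $r$ is almost surely regular for $Z\cup(P_J\cap\nb_{10R}(Q))$. We consider only such values of $r$.

\smallskip\noindent\textbf{Step 2: The choice of radius.}
We claim that there is an $r\in(R,2R)$ such that
\begin{equation}\label{mean}
\EE\,\kappa(S_j,r)\le(16/e^2+2\epsilon)V+CA\quad\text{for }0\le j\le J.
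\end{equation}
Let $\phi:X\to[0,1]$ be a $1$-Lipschitz function which equals $1$ on $\nb_{2R}(Q)$ and vanishes outside $\nb_{2R+1}(Q)$. Then $\int\phi\le V+CA$. Set
$$\Psi_j(r)=\sum_{p\in P_j}\int_{\Theta(p,P_j,r)}\phi(\exp_pr\xi)\,d\xi.$$
In polar coordinates on the Voronoi cells, the integral of $\phi$ over $\nb_r(P_j)$ is $\int_0^r\Psi_j(t)\sinh^2t\,dt$. A point $x$ lies in $\nb_r(P_j)$ with probability $1-e^{-\lambda_jv(x,r)}$. Taking expectations and differentiating, we obtain
\begin{equation}\label{Psi}
\EE\Psi_j(r)=\int_X\phi(x)\,\frac{\lambda_ja(x,r)e^{-\lambda_jv(x,r)}}{\sinh^2r}\,dx.
\end{equation}

The sets $\Theta(p,P_j,r)$ decrease with $r$. On $\nb_{2R}(p)$ the function $\phi$ equals $1$ if $p\in Q$, and it is constant unless $p\in\nb_{4R+1}(\partial Q)$. Hence for $r<s\le2R$ we have
$$\sum_{p\in P_j\cap Q}\frac{\theta(p,P_j,r)-\theta(p,P_j,s)}{s-r}\le\frac{\Psi_j(r)-\Psi_j(s)}{s-r}+4\pi\,\#\bigl(P_j\cap\nb_{4R+1}(\partial Q)\bigr).$$
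Take expectations and let $s\to r$, using Fatou's lemma on the left. The integrand in (\ref{Psi}) is Lipschitz on $[R,2R]$, uniformly for $x$ in the compact support of $\phi$. So for almost every $r$ we may differentiate under the integral, and (\ref{hbound}) gives
$$\EE\sum_{p\in P_j\cap Q}k(p,P_j,r)\le\int_X\phi(x)h(x,r)\,dx+CA.$$

If $p\in S_j-U^*$ then $k(p,S_j,r)=k(p,P_j,r)$. For $p\in S_j\cap U^*$ we use the second inequality of (\ref{kbounds}) and Mecke's formula, noting that the expected number of lifts of points of $P_j$ in a ball of radius $2r$ is at most $\Lambda\beta$. This yields
$$\EE\,\kappa(S_j,r)\le\int_X\phi(x)h(x,r)\,dx+\Lambda\int_{U^*}\bigl(k(p,\{p\},r)+2\pi\Lambda\beta\bigr)\,dp+CA.$$
The right side does not depend on $j$. Since $\theta$ is monotone with values in $[0,4\pi]$, the mean of $k(p,\{p\},r)$ over $[R,2R]$ is at most $4\pi\sinh2R\cosh2R$. By the choice of $R$ and (\ref{delta}), the mean of the right side is therefore at most $(16/e^2+2\epsilon)V+CA$. The claim follows, and we fix $r$ from now on.

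\smallskip\noindent\textbf{Step 3: Passing from one stage to the next.}
For $1\le j\le J+1$ set $m_j=\sum_{p\in S_j-S_{j-1}}n(p,S_j,r)$. By Lemmas \ref{GB} and \ref{handles}, we can build $\Omega=\nb_r(S_{J+1})$ from the empty set by attaching handles, in such a way that $\sigma$ never exceeds
$$Y=\frac1{4\pi}\max_{j\le J}\kappa(S_j,r)+\max_{j\le J}m_j+m_{J+1}.$$

The lifts of a point of $U$ are $\delta$-separated. So for $j\le J$, Mecke's formula gives $\EE m_j\le(\Lambda/J)(n_\delta+\Lambda\beta)V\le\epsilon V$.

The set $Z$ has at most $CA$ points in $\nb_1(\partial Q)$ and at most $V/v_0$ others. Each of the latter belongs to $Z'$ with probability $e^{-\Lambda v_0}$. The preimage of $Z$ is $\mu$-separated, and conditioning on $z\in Z'$ only deletes points from the Poisson process. Hence the conditional expectation of $n(z,S_{J+1},r)$ is at most $n_\mu+\Lambda\beta$. By (\ref{Lambda}) we have $\EE m_{J+1}\le\epsilon V+CA$.

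Now let $j\le J$, and suppose that one point, lying over $x\in U$, is added to the process. This affects only those terms of $\kappa(S_j,r)$ and $m_j$ which belong to points of $\nb_{4R}(x)$. By (\ref{kbounds}), each of the two sums changes by at most $C(1+\#(S_J\cap\nb_{8R}(x)))^2$, and the second moment of this quantity is at most $C$. By the Poincar\'e inequality both sums have variance at most $CV$. Consequently each of the maxima in the definition of $Y$ has expectation exceeding the largest individual expectation by at most $J\sqrt{CV}\le\epsilon V+C$. With (\ref{mean}) we obtain
\begin{equation}\label{EY}
\EE Y\le(c_0+5\epsilon)V+C(1+A).
\end{equation}

\smallskip\noindent\textbf{Step 4: The tubes.}
Let the $T_i$ be closed tubes obtained by slightly enlarging the components of $\{\ell<\mu\}$ which meet $Q$. By Sard's theorem we may choose their radii so that each $\partial T_i$ is transverse to the spheres of radius $r$ about points of $S_{J+1}$ and to their circles of intersection, and misses the vertices of $\partial\Omega$. The sets $Q-\bigcup T_i$ and $Q\cap\partial T_i$ lie in $Q_\mu\subset\inter\Omega$. Each $\partial T_i$ meets $Q$, since $Q$ is connected and is not contained in a tube.

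Let $m$ be the number of curves in which $\partial\Omega$ meets $\bigcup\partial T_i$. These curves lie outside $Q$, so they lie on spheres whose centers are in $\nb_{2R}(\partial Q)$. In $\HH^3$, a sphere of radius $r$ meets at most $C$ lifts of tubes. The boundary of a lift meets a sphere in a universally bounded number of curves, and meets a circle transverse to it in at most four points. Every curve of $\partial\Omega\cap\partial T_i$ is either the image of an entire curve of the first kind, or contains the image of such a point. Hence
$$m\le C\sum_{p\in S_{J+1}\cap\nb_{2R}(\partial Q)}\bigl(1+n(p,S_{J+1},r)\bigr),$$
and as in Step 3 we find that $\EE m\le CA$.

Let $W$ be the union of $\Omega$ with a regular neighborhood of $\bigcup\partial T_i-\inter\Omega$. This last surface is a union of subsurfaces of tori, has no closed component, and has $m$ boundary curves. It can therefore be cut into disks by at most $2m$ arcs. Thus $W$ is obtained from $\Omega$ by attaching at most $2m$ handles of index $1$, followed by handles of index $2$, and it has width at most $1+Y+2m$. By (\ref{EY}), some outcome of the process gives the required bound.
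\end{proof}

\section{Chains of Heegaard splittings}\label{sec:chains}

In this section $Q$ is a compact, connected, orientable, irreducible $3$-manifold with infinite fundamental group, whose boundary is empty or incompressible. We work in the PL category.

A \emph{compression body} $D$ is obtained from $F\times I$, where $F=\partial_+D=F\times\{1\}$ is a closed, connected, orientable surface, by attaching $2$-handles along $F\times\{0\}$ and capping off some of the resulting spheres. We set $\partial_-D=\partial D-\partial_+D$, and we allow $\partial_-D$ to have sphere components.

\begin{definition}
A compact subset of $\inter Q$ is \emph{slight} if it is contained in a regular neighborhood of the union of $\partial Q$ with a finite graph.
\end{definition}

Slightness is preserved by isotopy and by passing to subsets. If $W$ is obtained from a slight submanifold $W'$ by attaching $0$-handles and $1$-handles in $\inter Q$, then $W$ is a regular neighborhood of the union of $W'$ with a graph, and so $W$ is slight.

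\begin{definition}
A \emph{$G$-chain} is a finite sequence of compact, connected $3$-dimensional submanifolds $B_1,\ldots,B_n$ of $\inter Q$, called \emph{blocks}, together with splittings $B_i=C_i\cup D_i$ into compression bodies along surfaces of genus at most $G$, such that:
\begin{enumerate}
\item for $i<j$, the set $B_i\cap B_j$ is a union of common components of $\partial_-D_i$ and $\partial_-C_j$;
\item each component of $\partial_-C_j$ lies in $\partial_-D_i$ for some $i<j$.
\end{enumerate}
In particular $C_1$ is a handlebody.
\end{definition}

\begin{proposition}\label{thin}
Suppose that $\inter Q$ contains a submanifold of width at most $G$ which is not slight. Then there is a $G$-chain whose union is not slight, and in which every boundary component of every block is incompressible in $Q$.
\end{proposition}

\begin{proof}
A submanifold of width at most $G$ is the union of a $G$-chain. Each block consists of one handle together with collars on the boundary components to which it is attached.

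Among all $G$-chains whose union $W$ is not slight, choose one for which the list of genera of the splittings, written in non-increasing order, is lexicographically least. Here a proper initial segment of a list precedes the list; this ordering is a well-ordering. Subject to this, minimize the sum of $3\operatorname{genus}(F)^2+1$ over the components $F$ of $\partial W$. This sum decreases when $\partial W$ is compressed or loses a component.

Suppose that a sphere $S$ is a boundary component of a block. It bounds a ball $E\subset Q$, and we delete all blocks contained in $E$. If $S$ lies in a remaining block, we use $E$ to cap off the corresponding compression body. The new union contains $W$, so it is not slight. If $S$ lies in no remaining block, the new union is disjoint from $E$. It is again not slight, since adding the $0$-handle $E$ gives a set containing $W$. In both cases minimality is contradicted. So there are no such spheres.

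Suppose that some $C_j$ is a product. Then $\partial_-C_j$ lies in some $\partial_-D_i$, and $D_i\cup B_j$ is a compression body. We may thus absorb $B_j$ into $B_i$, contradicting minimality. Suppose that some $D_i$ is a product. If $\partial_-D_i$ lies in some $\partial_-C_j$, we absorb $B_i$ into $C_j$ in the same way. Otherwise $\partial_-D_i\subset\partial W$, and $W$ is obtained from the union of the other blocks by attaching collars, $0$-handles and $1$-handles. We may then delete $B_i$. So none of the compression bodies is a product.

Suppose that the splitting surface $S$ of some $B_i$ is weakly reducible: it contains disjoint essential curves $\alpha$ and $\beta$ bounding disks in $C_i$ and $D_i$ respectively. We attach the $2$-handle along $\beta$ before the $1$-handle dual to $\alpha$. This replaces $B_i$ by blocks whose splitting surfaces are the components of $S$ compressed along $\alpha$, followed by blocks whose splitting surfaces are the components of $S$ compressed along $\beta$. All of these have smaller genus than $S$, which again contradicts minimality.

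Casson and Gordon \cite{CG} showed that if a manifold has a Heegaard splitting which is not weakly reducible, and in which neither compression body is a product or has a sphere in its negative boundary, then the boundary of the manifold is incompressible in it. So $\partial B_i$ is incompressible in $B_i$ for each $i$.

If $\bigcup\partial B_i$ were compressible in $Q$, it would have a compressing disk with interior disjoint from it. This disk cannot lie in a block, so its interior lies outside $W$ and its boundary lies in some $\partial_-D_i\cap\partial W$. Adding a neighborhood of the disk to $D_i$ enlarges $W$, preserves the list of genera, and compresses $\partial W$. This last contradiction completes the proof.
\end{proof}

\begin{lemma}\label{notslight}
Suppose that $Q$ is not the product of a surface with an interval, and that $X=\inter Q$ has a complete hyperbolic metric without cusps. Let $Q'\subset X$ be the complement of an open collar of $\partial Q$. Let $T_1,\ldots,T_m\subset X$ be disjoint tubes about closed geodesics. Then a compact set $W\subset X$ which contains $Q'-\bigcup T_i$ and every $\partial T_i$ is not slight.
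\end{lemma}

\begin{proof}
Suppose that $W$ is slight. After enlarging the graph, we may assume that $W$ lies in the interior of a compression body $H\subset Q$ with $\partial_-H=\partial Q$. Now $H$ is irreducible, and $\pi_1(H)$ is a free product of a free group and groups of surfaces of genus at least $2$. So each torus $\partial T_i$ compresses in $H$, and it bounds in $H$ either a solid torus or a submanifold of a ball. The inclusion of $X-\inter T_i$ in $X$ is $\pi_1$-surjective, and $\pi_1(X)$ is not cyclic. The region in question must therefore be $T_i$. Hence $Q'\subset\inter H$.

If $Q$ is closed this is absurd. Otherwise the components of $\partial Q'$ are incompressible in $H$, and so are parallel to components of $\partial_-H$. Since $Q'$ does not meet $\partial H$, it is the region between two parallel surfaces. This contradicts the assumption that $Q$ is not a product.
\end{proof}

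\section{Assembling the pieces}\label{sec:proofs}

We now prove the theorems of the introduction. The following proposition combines the results of the last two sections.

\begin{proposition}\label{piece}
For every $\epsilon>0$ there is a constant $C$ with the following property. Let $X$ be a complete, orientable hyperbolic $3$-manifold without cusps. Let $Q\subset X$ be a compact, connected $3$-dimensional submanifold, with empty or incompressible boundary, such that $X-\inter Q\cong\partial Q\times[0,\infty)$. Suppose that each component of $\partial Q$ lies in the $1$-neighborhood of an immersed closed minimal surface of the same genus. Set
$$G=(c_0+\epsilon)\vol(Q)+C(1+\chibar(\partial Q)).$$
Then either $\Hg(Q)\le G$, or $Q$ contains a connected incompressible surface of genus at most $G$ which is not boundary-parallel. If $Q$ is closed, then $\pi_1(Q)$ has a non-free subgroup of rank at most $G$.
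\end{proposition}

\begin{proof}
If $Q$ is a product $F\times I$ then $\Hg(Q)\le\operatorname{genus}(F)$, and there is nothing to prove. Assume that it is not.

By the Gauss equation and the Gauss--Bonnet theorem, an immersed closed minimal surface $F$ has area at most $2\pi\chibar(F)$. At a point with principal curvatures $\pm c$, the Jacobian of its normal exponential map is $\cosh^2t-c^2\sinh^2t\le\cosh^2t$, up to the first focal point. So $\vol\nb_t(F)\le2\pi\chibar(F)e^{2t}$, and (\ref{collar}) holds with $A=2\pi e^2\chibar(\partial Q)$.

Identify $X$ with the interior of the copy of $Q$ obtained by compactifying its ends. Proposition \ref{sweep} gives a submanifold of width at most $G$, which is not slight by Lemma \ref{notslight}. Let $B_1,\ldots,B_n$ be the chain given by Proposition \ref{thin}. The components of the $\partial B_i$ are incompressible and have genus at most $G$.

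If they are all boundary-parallel, they cut $Q$ into product regions lying in a collar of the boundary, and one further region homeomorphic to $Q$. The blocks are among these regions. Since their union is not slight, the last region is a block, and so $\Hg(Q)\le G$.

Finally, $\pi_1(B_1)$ injects into $\pi_1(Q)$. It has rank at most $G$, because $B_1$ is obtained from the handlebody $C_1$ by attaching $2$-handles and $3$-handles. If $Q$ is closed, this group either equals $\pi_1(Q)$ or contains the group of a closed surface of positive genus. In neither case is it free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
Apply Proposition \ref{piece} with $Q=N$, taking $X$ to be the complete hyperbolic manifold whose convex core is $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By work of Freedman, Hass and Scott \cite[Theorems 5.1 and 6.2]{FHS}, we may isotope $\calf$ so that each component either is a minimal surface, or bounds an arbitrarily thin tubular neighborhood of a one-sided minimal surface. In both cases it is homotopic to a minimal immersion by a homotopy whose tracks have length less than $1$.

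Let $Q$ be a component of the manifold obtained by cutting $M$ along $\calf$, and let $X$ be the cover of $M$ corresponding to $\pi_1(Q)$. Then $Q$ lifts to a compact core of $X$ with incompressible boundary. By Bonahon's theorem \cite{Bon}, the complement of such a core is a product. Every connected incompressible surface in $Q$ is boundary-parallel, because $\calf$ is full. Proposition \ref{piece} therefore gives
$$\Hg(Q)\le(c_0+\epsilon)\vol(Q)+C(1+\chibar(\partial Q)).$$

The product of a surface of genus $g$ with an interval has a handle decomposition with $2g$ handles of index $1$. It follows from a minimal Heegaard splitting that $Q$ can be built from the empty set with at most $\Hg(Q)+\sum_F(2\operatorname{genus}(F)+1)$ handles of index $1$, where $F$ ranges over the components of $\partial Q$. Regluing along a component of $\calf$ requires one more $1$-handle, together with handles of higher index. The number of $1$-handles in any handle decomposition of $M$ is an upper bound for $\Hg(M)$. Since $4g+3\le6(2g-2)$ for $g\ge2$, we obtain
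$$\Hg(M)\le\sum_Q\Hg(Q)+6\chibar(\calf).$$
We have $\sum\vol(Q)=\vol(M)$ and $\sum\chibar(\partial Q)=2\chibar(\calf)$, and there are at most $1+\chibar(\calf)$ pieces. The inequality of the theorem follows. The last assertion holds because $1/c_0=5.803\ldots$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extremal}]
For $n\ge5$, the L\"obell polyhedron is the compact right-angled hyperbolic polyhedron whose faces are two $n$-gons and $2n$ pentagons. A four-coloring of its faces defines a homomorphism from its reflection group onto $\ZZ_2^3$, whose kernel is the group of a closed, orientable hyperbolic $3$-manifold $L_n$. We have $\vol(L_n)/n\to10v_3$, where $v_3=1.0149\ldots$ is the volume of the regular ideal tetrahedron \cite[Section 2]{MPV}.

The reflection group has abelianization $\ZZ_2^{2n+2}$, so $\pi_1(L_n)$ maps onto $\ZZ_2^{2n-1}$. Every closed, orientable $3$-manifold satisfies
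$$\dim H_1(M;\ZZ_2)\le\operatorname{rank}\pi_1(M)\le\Hg(M).$$
Thus $\tau(L_n)\ge2n-1$ for each of the three choices of $\tau$.

Since $5v_3<5.08$, a manifold $M$ as in the statement has $\vol(M)\le5.08g$ when $g$ is large. It also has $\Hg(M)\ge g$. Theorem \ref{main}, with $c_0+\epsilon=0.18$, gives
$$g\le0.92g+C(1+\chibar(\calf))$$
for every full system $\calf$. For large $g$ this implies $\chibar(\calf)\ge0.07g/C\ge\vol(M)/(80C)$. In particular $\calf$ is non-empty, and $M$ is Haken.
\end{proof}

\end{document}
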